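# A finite-scale theorem on sums, and convergence rates for fully nonlinear elliptic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantitative form of the Crandall–Ishii theorem on sums. The two test polynomials can be chosen to touch on balls whose radius is a power of the error allowed in the matrix inequality. It follows that periodic homogenization of uniformly elliptic equations, convex or not, holds with rate $\varepsilon^{1/(3n+5)}$, whatever the ellipticity constants. It also follows that monotone schemes for arbitrarily degenerate Isaacs equations converge at an explicit algebraic rate. By a separate argument we obtain the optimal homogenization rate $O(\varepsilon)$ on $\mathbb R^n$ for convex operators that are only Lipschitz.

## 1. Introduction

### 1.1. Previous results

Kim and Lee [KL] studied periodic homogenization of $F(D^2u^\varepsilon,x,x/\varepsilon)=0$. They proved the rate $O(\varepsilon)$ when $F$ is uniformly elliptic, concave and $C^{2,1}$, and higher-order expansions when $F$ is smoother. These hypotheses exclude the main examples: Bellman operators are not smooth, and Isaacs operators are neither convex nor concave.

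For nonsmooth convex operators, Camilli and Marchi [CM] obtained a rate $\varepsilon^\gamma$ with $\gamma$ tied to the Evans–Krylov exponent. For nonconvex operators, Caffarelli and Souganidis [CS2] obtained an algebraic rate, and Armstrong and Smart [AS] did so in random media. Those exponents are not explicit. They rest on $W^{2,\delta}$-type estimates, whose exponent tends to zero as the ellipticity ratio grows [ASS]. Sprekeler and Tran [ST] recently proved a rate under a Cordes condition.

The same difficulty arises for monotone approximation schemes, which converge in great generality [BS]. For convex equations, possibly degenerate, rates are due to Krylov [K1] and Barles and Jakobsen [BJ]. For nonconvex *uniformly elliptic* equations, algebraic rates are due to Caffarelli and Souganidis [CS1], Turanova [T] and Krylov [K2]. As noted in [K2], these rates are not explicit and may depend on the ellipticity. For *degenerate* Isaacs equations, rates were known in special cases: one dimension [J1], obstacle-type problems [J2, BMZ], and equations of order less than two [BCJ]. To my knowledge, no algebraic rate was known in the general second-order case.

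The two problems have a common obstacle. The theorem on sums [CIL, Theorem 3.2] produces test polynomials that touch only at an infinitesimal scale. An approximation with its own length scale can use only polynomials that touch on a larger ball. In [CS1, CS2] this gap is bridged by elliptic regularity. We show that it can be bridged for arbitrary semicontinuous functions.

### 1.2. New results

All balls are closed. For a symmetric matrix $M\in\mathcal S^n$, write $M[a]=Ma\cdot a$, and let $|M|$ be the operator norm. In the spirit of [CS1], write $(p,X)\in J^+_\rho u(x)$ if $u(x)$ is finite and
$$u(x+z)\le u(x)+p\cdot z+\tfrac12X[z]\qquad\text{for all }|z|\le\rho .$$
Define $J^-_\rho$ by the reverse inequality.

**Theorem 1 (finite-scale theorem on sums).** *There are $c_n\in(0,\frac12]$ and $C_n$, depending only on $n$, with the following property. Let $\alpha,r>0$ and $\eta\in(0,1]$. Let $u:B_r(x_0)\to[-\infty,\infty)$ be upper semicontinuous and $v:B_r(y_0)\to(-\infty,\infty]$ lower semicontinuous. Suppose that*
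$$\Phi(x,y)=u(x)-v(y)-\tfrac\alpha2|x-y|^2$$
*attains a finite maximum at $(x_0,y_0)$. Put $p_0=\alpha(x_0-y_0)$ and*
$$\rho=c_n\,\eta^{3(n+1)/2}\,r .$$
*Then there are $x\in B_{r/2}(x_0)$, $y\in B_{r/2}(y_0)$, $(p,X)\in J^+_\rho u(x)$ and $(q,Y)\in J^-_\rho v(y)$ such that*

(a) $X[a]-Y[b]\le3\alpha|a-b|^2+\alpha\eta(|a|^2+|b|^2)$ *for all* $a,b\in\mathbb R^n$;

(b) $|X|+|Y|\le C_n\alpha$ *and* $|p-p_0|+|q-p_0|\le C_n\alpha r$;

(c) $\Phi(x,y)\ge\Phi(x_0,y_0)-C_n\alpha r^2$.

**Homogenization.** Let $F(M,x,y)$ be $\mathbb Z^n$-periodic in $y$. Assume that, for some $0<\lambda\le\Lambda$ and $K$:

(F1) $\lambda\operatorname{tr}P\le F(M+P,x,y)-F(M,x,y)\le\Lambda\operatorname{tr}P$ for $P\ge0$, and $|F(0,x,y)|\le K$;

(F2) $|F(M,x,y)-F(M,x',y')|\le K(1+|M|)(|x-x'|+|y-y'|)$.

The effective operator $\bar F(M,x)$ is the unique constant for which the cell problem
$$F(M+D^2w,x,y)=\bar F(M,x)\tag{1.1}$$
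has a periodic viscosity solution $w=w(y;M,x)$.

**Theorem 2.** *Assume (F1) and (F2). Let $\Omega$ be a bounded $C^2$ domain and $g\in C^2(\bar\Omega)$. Let $u^\varepsilon,u\in C(\bar\Omega)$ be the viscosity solutions of $F(D^2u^\varepsilon,x,x/\varepsilon)=0$ and $\bar F(D^2u,x)=0$ in $\Omega$ with boundary values $g$. Then for $\varepsilon\in(0,1)$,*
$$\|u^\varepsilon-u\|_{L^\infty(\Omega)}\le C\varepsilon^{1/(3n+5)},\qquad C=C(n,\lambda,\Lambda,K,\Omega,\|g\|_{C^2}).$$

**Degenerate Isaacs equations.** On an open set $\Omega\subseteq\mathbb R^n$, consider
$$\mathcal I[u]:=\inf_i\sup_j\big\{-\operatorname{tr}(\sigma_{ij}\sigma_{ij}^TD^2u)-b_{ij}\cdot Du+c_{ij}u-f_{ij}\big\}=0.\tag{1.2}$$
The indices range over arbitrary sets and the $\sigma_{ij}$ are $n\times n'$ matrices. All coefficients are bounded by $K$ and are $K$-Lipschitz in $x$, and $c_{ij}\ge c_0>0$. No nondegeneracy is assumed, so one of the variables may be time.

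Let $G\subseteq\bar\Omega$ be closed and nonempty, for example an unstructured grid, and let $G^\circ=\{x\in G:\operatorname{dist}(x,\partial\Omega)>h\}$. A *monotone scheme* with stencil radius $h>0$ and consistency error $\tau\ge0$ assigns a number $S[\varphi](x)$ to each function $\varphi$ on $G$ and each $x\in G^\circ$, subject to two conditions:

(S1) If $\varphi\le\psi$ on $G\cap B_h(x)$ and $\varphi(x)=\psi(x)$, then $S[\varphi](x)\ge S[\psi](x)$.

(S2) For polynomials $P$ of degree at most two, $|S[P](x)-\mathcal I[P](x)|\le\tau(1+|P(x)|+|DP(x)|+|D^2P|)$.

This covers the usual monotone finite-difference and semi-Lagrangian schemes; see [DJ].

**Theorem 3.** *Let $u\in C^{0,\beta}(\bar\Omega)$, $0<\beta\le1$, be a bounded viscosity solution of (1.2). Let $u_h$ be bounded and continuous on $G$, with $S[u_h]=0$ on $G^\circ$. If $d:=h^{1/(3n+5)}+\tau^{1/2}\le1/C$, then*
$$\sup_G|u_h-u|\le Cd^\beta+\sup\{|u_h-u|(x):x\in G,\ \operatorname{dist}(x,\partial\Omega)\le Cd\}.$$
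*Here $C$ depends only on $n,n',K,c_0,\beta$ and $\|u\|_{C^{0,\beta}}$, and an empty supremum is zero.*

For $\Omega=\mathbb R^n$, it is classical that the bounded solution is Hölder continuous, and Lipschitz if $c_0$ is large. If $\tau\le Ch$, the error is then $O(h^{\beta/(3n+5)})$.

**The optimal rate for convex operators.**

**Theorem 4.** *Let $F=F(M,y)$ satisfy (F1) and (F2) and be convex or concave in $M$. Let $|f|,|Df|,|D^2f|\le K$ a.e., with $f\in W^{2,\infty}(\mathbb R^n)$. Then the bounded solutions of*
$$u^\varepsilon-F(D^2u^\varepsilon,x/\varepsilon)=f,\qquad u-\bar F(D^2u)=f\qquad\text{in }\mathbb R^n$$
*satisfy $\|u^\varepsilon-u\|_\infty\le C(n,\lambda,\Lambda,K)\,\varepsilon$ for $\varepsilon\in(0,1)$.*

The order $\varepsilon$ is optimal already for smooth linear operators, because the first-order term of the two-scale expansion need not vanish [GTY]. Theorem 4 does not cover boundaries or general dependence on the slow variable. I do not claim that the exponents in Theorems 1–3 are sharp.

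## 2. The main estimate

In Sections 2 and 3, the constants $c,C>0$ depend only on $n$.

**Proposition 5.** *Let $u\le v$ be bounded $2$-Lipschitz functions on $\mathbb R^n$ with $u(0)=v(0)$, such that $u+\frac12|x|^2$ and $-v+\frac12|x|^2$ are convex. Let $\eta\in(0,1]$, $\rho=\eta^{3(n+1)/2}$ and $E=\{v-u\le40\eta\}$. Then there are $x,y\in E$, $p,q\in\mathbb R^n$ and a single matrix $M\in\mathcal S^n$ such that, for all $|z|\le1$,*
$$\begin{aligned}u(x+\rho z)&\le u(x)+\rho\,p\cdot z+\rho^2\big(\tfrac12M[z]+C\eta\big),\\ v(y+\rho z)&\ge v(y)+\rho\,q\cdot z+\rho^2\big(\tfrac12M[z]-C\eta\big).\end{aligned}\tag{2.1}$$

The idea is as follows. From the shapes of $u$ and $v$ at scale $\rho$ we build two translation-invariant monotone equations, and we interpolate between them. The derivatives of the solution $w$ in space and in the interpolation parameter solve equations with the *same* linear operator, as in Evans's adjoint method [E2]. We can therefore run an Aleksandrov–Bakelman–Pucci counting argument with the $2n$-parameter family of perturbations $\xi\cdot x+t\cdot Dw$. The contact points have only $n$ dimensions available. This forces $Dw$ to be almost affine near one of them.

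*Proof.* **Step 1: profiles.** For a continuous function $\varphi$ and $|z|\le1$, define
$$\Pi_x\varphi(z)=\rho^{-2}\Big(\operatorname*{avg}_{B_{\rho\sqrt\eta}(x+\rho z)}\varphi-\varphi(x)\Big),\qquad \mathcal D\varphi(x)=\rho^{-2}\Big(\operatorname*{avg}_{B_{3\rho}(x)}\varphi-\varphi(x)\Big).$$
The convexity assumptions give $\mathcal Du\ge-5$, $\mathcal Dv\le5$, and
$$u(x+\rho z)-u(x)\le\rho^2(\Pi_xu(z)+\eta),\qquad v(x+\rho z)-v(x)\ge\rho^2(\Pi_xv(z)-\eta).\tag{2.2}$$

Fix a finite set $H\subset B_1$ that contains $0,\pm e_1,\dots,\pm e_n$ and is $\rho\eta$-dense in $B_1$. By restriction, we also regard $\Pi_x\varphi$ as an element of $\mathbb R^H$, which carries the maximum norm. For $a\in\mathbb R^H$ put
$$\delta(a)=\inf_{p\in\mathbb R^n}\max_{z\in H}\,(a(z)-p\cdot z)^+,$$
$$A_0^+(a)=\min\Big\{20\eta,\ \inf_{x\in E}\delta(\Pi_xu-a)\Big\},\qquad A_0^-(a)=\min\Big\{20\eta,\ \inf_{y\in E}\delta(a-\Pi_yv)\Big\}.$$
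Both functions $A_0^\pm$ take values in $[0,20\eta]$, are $1$-Lipschitz, and are unchanged when a linear function of $z$ is added to $a$. Moreover, $A_0^+$ is nonincreasing and $A_0^-$ is nondecreasing.

Mollifying on $\mathbb R^H$ gives smooth functions $A^\pm$ with the same properties, with bounded derivatives of all orders, and with $|A^\pm-A_0^\pm|\le\eta$. In particular,
$$A^+(\Pi_xu)\le\eta\quad\text{and}\quad A^-(\Pi_xv)\le\eta\qquad\text{for }x\in E.\tag{2.3}$$

**Step 2: interpolation.** Let $f$ be a mollification of $(u+v)/2$ that differs from it by at most $\eta$. Then $|Df|\le2$ and all derivatives of $f$ are bounded. For $\theta\in[0,1]$, set
$$\Gamma_\theta=\theta(8\eta-A^+)+(1-\theta)(A^--8\eta),$$
and consider the equation
$$w(x)-\eta\mathcal Dw(x)-\Gamma_\theta(\Pi_xw)=f(x),\qquad x\in\mathbb R^n.\tag{2.4}$$
By Step 1, the partial derivatives $\gamma_z=\partial\Gamma_\theta/\partial a(z)$ satisfy
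$$\gamma_z\ge0,\qquad\sum_{z\in H}\gamma_z\le1,\qquad\sum_{z\in H}\gamma_z\,z=0.\tag{2.5}$$

Let $\kappa=(1+2\rho^{-2})^{-1}$. On the space $C_b(\mathbb R^n)$ of bounded continuous functions, define
$$\mathcal Tw(x)=w(x)+\kappa\big(f(x)-w(x)+\eta\mathcal Dw(x)+\Gamma_\theta(\Pi_xw)\big).$$
By (2.5) and the choice of $\kappa$, this map preserves order. Also $\mathcal T(w+s)=\mathcal Tw+(1-\kappa)s$ for constants $s$. Hence $\mathcal T$ is a contraction and (2.4) has a unique solution $w_\theta\in C_b$. Iterating $\mathcal T$ shows that subsolutions in $C_b$ lie below $w_\theta$ and supersolutions lie above it.

The function $u+\eta$ is a subsolution for $\theta=1$. The required inequality is
$$u+\eta-f\le\eta\mathcal Du+8\eta-A^+(\Pi_xu).$$
On $E$, the left side is at most $2\eta$, and the right side is at least $2\eta$ by (2.3). Off $E$, the left side is at most $-18\eta$ and the right side is at least $-17\eta$. In the same way, $v-\eta$ is a supersolution for $\theta=0$. Since $u(0)=v(0)$,
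$$w_1(0)-w_0(0)\ge2\eta.\tag{2.6}$$

**Step 3: linearization.** The map $\mathcal T$ is $C^1$ in $(w,\theta,f)$, and $\|D_w\mathcal T\|\le1-\kappa$. By the implicit function theorem, the solution of (2.4) is a $C^1$ function of $(\theta,f)$ with values in $C_b$. The equation commutes with translations, and $a\mapsto f(\cdot+a)$ is $C^1$ into $C_b$. Hence $w_\theta\in C^1(\mathbb R^n)$, and (2.4) may be differentiated in both $\theta$ and $x$.

By (2.6), we can fix $\theta\in(0,1)$ such that $Z:=\eta^{-1}\partial_\theta w_\theta$ satisfies $Z(0)\ge2$. Write $w=w_\theta$ and
$$L\psi(x)=\eta\mathcal D\psi(x)+\sum_{z\in H}\gamma_z(\Pi_xw)\,\Pi_x\psi(z).$$
Then
$$Z-LZ=g:=16-\eta^{-1}(A^++A^-)(\Pi_xw),\qquad Dw-L(Dw)=Df.\tag{2.7}$$
The comparison argument of Step 2 applies to $I-L$. Since $g\le16$ and $|Df|\le2$, it gives $Z\le16$ and $|Dw|\le2$.

By (2.5), $L$ annihilates affine functions and $L(|x|^2)\le11$. At a global maximum point of $\psi$ we have $L\psi\le\eta\mathcal D\psi\le0$.

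**Step 4: contact points.** For $\xi,t\in B_{1/100}$, let
$$\psi_{\xi,t}(x)=Z(x)+\xi\cdot x+t\cdot Dw(x)-\tfrac1{100}|x|^2 .$$
This function attains its global maximum. Let $x$ be any maximum point. Comparison with the value at $0$ gives $|x|\le C$ and $Z(x)\ge1$. By (2.7),
$$0\ge\eta\mathcal D\psi_{\xi,t}(x)\ge L\psi_{\xi,t}(x)\ge Z(x)-g(x)-\tfrac4{100}-\tfrac{11}{100}\ge-g(x)\ge-16 .$$
Thus $g(x)\ge0$ and $-\mathcal D\psi_{\xi,t}(x)\le16/\eta$. In other words,
$$(A^++A^-)(\Pi_xw)\le16\eta,\tag{2.8}$$
$$\operatorname*{avg}_{B_{3\rho}(x)}|\psi_{\xi,t}-\psi_{\xi,t}(x)|\le16\rho^2/\eta.\tag{2.9}$$

**Step 5: counting.** Cover $B_C$ by at most $C\rho^{-n}$ closed cubes of diameter $\rho$. For each cube, the set of $(\xi,t)$ such that $\psi_{\xi,t}$ has a maximum point in that cube is compact. For some cube, this set $\Sigma\subset\mathbb R^{2n}$ has measure $|\Sigma|\ge c\rho^n$.

Fix one of the maximum points $x_*$ in this cube, and put
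$$W(z)=\rho^{-2}\big(w(x_*+\rho z)-w(x_*)\big).$$
Every $x$ in the cube satisfies $B_{2\rho}(x_*)\subset B_{3\rho}(x)$. Apply (2.9) to two parameters $(\xi,t),(\xi',t')\in\Sigma$ and subtract the two functions. The terms $Z$ and $|x|^2$ cancel, leaving
$$\inf_{s\in\mathbb R}\int_{B_2}\big|(\xi-\xi')\cdot z+(t-t')\cdot DW(z)-s\big|\,dz\le C\rho/\eta.\tag{2.10}$$

Taking $t=t'$ shows that each slice $\{\xi:(\xi,t)\in\Sigma\}$ has diameter at most $C\rho/\eta$. By Fubini's theorem, the projection of $\Sigma$ onto the $t$ variable has measure at least $c\eta^n$. This projection lies in $B_1$. By Fubini's theorem again, for each $i$ it contains two points with $t-t'=s_ie_i$ and $s_i\ge c\eta^n$. Inserting these in (2.10) yields affine functions $\ell_i$ with
$$\int_{B_2}|\partial_iW-\ell_i|\le C\rho\,\eta^{-n-1}=C\eta^{(n+1)/2}.$$

Testing the distributional identity $\partial_j\partial_iW=\partial_i\partial_jW$ against a fixed bump function gives $|\partial_j\ell_i-\partial_i\ell_j|\le C\eta^{(n+1)/2}$. Hence there is a polynomial $Q_0$ of degree at most two such that $W-Q_0$ has mean zero on $B_2$ and
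$$\|D(W-Q_0)\|_{L^1(B_2)}\le C\eta^{(n+1)/2}.$$
By the Sobolev–Poincaré inequality, the same bound holds for $W-Q_0$ in $L^{n/(n-1)}(B_2)$, read as $L^\infty$ if $n=1$. By Hölder's inequality, for $|z|\le1$,
$$\operatorname*{avg}_{B_{\sqrt\eta}(z)}|W-Q_0|\le C\eta^{-(n-1)/2}\eta^{(n+1)/2}=C\eta .$$
The function $Q(z)=\operatorname{avg}_{B_{\sqrt\eta}(z)}Q_0$ is again a polynomial of degree at most two, and we have shown
$$|\Pi_{x_*}w-Q|\le C\eta\quad\text{on }B_1.\tag{2.11}$$

**Step 6: conclusion.** By (2.8), $A_0^\pm(\Pi_{x_*}w)\le17\eta<20\eta$. So there are $x,y\in E$ and $p',q'\in\mathbb R^n$ such that, for $z\in H$,
$$\Pi_xu(z)\le\Pi_{x_*}w(z)+p'\cdot z+18\eta,\qquad\Pi_yv(z)\ge\Pi_{x_*}w(z)+q'\cdot z-18\eta .$$
The three profiles are bounded by $4/\rho$ and are $(2/\rho)$-Lipschitz on $B_1$. Taking $z=\pm e_i$ gives $|p'|+|q'|\le C/\rho$. Since $H$ is $\rho\eta$-dense, both inequalities hold on all of $B_1$ with $C\eta$ in place of $18\eta$.

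By (2.2) and (2.11), for $|z|\le1$,
$$\frac{u(x+\rho z)-u(x)}{\rho^2}\le Q(z)+p'\cdot z+C\eta,\qquad\frac{v(y+\rho z)-v(y)}{\rho^2}\ge Q(z)+q'\cdot z-C\eta .$$
At $z=0$ these give $|Q(0)|\le C\eta$. This proves (2.1) with $M=D^2Q$. ∎

## 3. Proof of Theorem 1

As in [CIL], we reduce to semiconvex functions by sup-convolution.

**Normalization.** Replace $u$ by $(u(x_0+rx)-u(x_0)-rp_0\cdot x)/(2\alpha r^2)$, and replace $v$ in the same way around $y_0$. We may then assume that $x_0=y_0=0$, $r=1$, $\alpha=\frac12$, and
$$u(0)=v(0)=0,\qquad u(x)-v(y)\le\tfrac14|x-y|^2 .$$
In particular $u\le\frac14$ and $v\ge-\frac14$. It suffices to treat small $\eta$ and to prove (a) with $C\eta$ in place of $\eta$, since $\eta$ can afterwards be replaced by $c\eta$.

**Regularization.** Put $\tilde u=u-640\eta|x|^2$, $\tilde v=v+640\eta|y|^2$, and
$$\hat u(\zeta)=\max\Big\{-1,\ \max_{x\in B_1}\big(\tilde u(x)-\tfrac12|x-\zeta|^2\big)\Big\},\qquad \hat v(\zeta)=\min\Big\{1,\ \min_{y\in B_1}\big(\tilde v(y)+\tfrac12|y-\zeta|^2\big)\Big\}.$$
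Then $-1\le\hat u\le\frac14$ and $-\frac14\le\hat v\le1$. Both functions are $2$-Lipschitz and have the convexity properties required in Proposition 5. For all $x,y,\zeta$,
$$\big(\tilde v(y)+\tfrac12|y-\zeta|^2\big)-\big(\tilde u(x)-\tfrac12|x-\zeta|^2\big)\ge640\eta(|x|^2+|y|^2).\tag{3.1}$$
Hence $\hat u\le\hat v$. Since $\hat u(0)\ge0\ge\hat v(0)$, the two functions agree at $0$.

Suppose that $\hat v(\zeta)-\hat u(\zeta)\le40\eta<\frac34$. Then neither truncation is active at $\zeta$. The points realizing the maximum and the minimum lie within distance $2$ of $\zeta$, and by (3.1) they lie in $B_{1/4}$.

Apply Proposition 5 to $\hat u,\hat v$, writing $s=\eta^{3(n+1)/2}$ for its scale. We obtain points $\zeta,\zeta'$, vectors $\hat p,\hat q$ and a matrix $M$. Adding (2.1) at $z$ and $-z$, and using the convexity properties, gives $|M|\le1+C\eta\le\frac32$. The Lipschitz bounds then give $|\hat p|+|\hat q|\le C$.

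Define matrices $X_0,Y_0$ by
$$X_0[a]=\min_z\big(M[z]+3|a-z|^2\big),\qquad Y_0[b]=\max_z\big(M[z]-3|b-z|^2\big).$$
Then $|X_0|,|Y_0|\le3$. Choosing $z=(a+b)/2$ in both formulas shows that
$$X_0[a]-Y_0[b]\le\tfrac32|a-b|^2.\tag{3.2}$$
The minimum is attained at $z=Ra$, where $R=(I+M/3)^{-1}$ has norm at most $2$.

**Return to $u$ and $v$.** Let $x'\in B_{1/4}$ realize $\hat u(\zeta)$, so that $\tilde u(x')\ge-1$. For $|a|\le\frac12$ and $z=Ra$, (2.1) gives
$$\begin{aligned}\tilde u(x'+sa)&\le\hat u(\zeta+sz)+\tfrac12|x'-\zeta+s(a-z)|^2\\&\le\tilde u(x')+s\,p'\cdot a+s^2\big(\tfrac12X_0[a]+C_1\eta\big),\end{aligned}$$
where $p'=R\hat p+(I-R)(x'-\zeta)$ satisfies $|p'|\le C$. Consequently the upper semicontinuous function
$$a\mapsto\tilde u(x'+sa)-s\,p'\cdot a-s^2\big(\tfrac12X_0[a]+16C_1\eta|a|^2\big)$$
attains its maximum over $B_{1/2}$ at some $a_*\in B_{1/4}$.

At $x=x'+sa_*\in B_{1/2}$ we therefore have a pair $(p,X)\in J^+_{s/4}u(x)$ with $|p|\le C$ and $X=X_0+C\eta I$. Comparison with $a=0$ gives $u(x)\ge-C$. The symmetric argument gives $y\in B_{1/2}$ and $(q,Y)\in J^-_{s/4}v(y)$ with $|q|\le C$, $Y=Y_0-C\eta I$ and $v(y)\le C$. Together with (3.2), these are (a), (b) and (c). ∎

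## 4. Proof of Theorem 2

We use the following standard facts; see [E1], [CC] and the Lipschitz estimates of [IL]. The operator $\bar F$ satisfies (F1), and it is convex in $M$ if $F$ is. The corrector in (1.1), normalized by $w(0;M,x)=0$, satisfies
$$\|w\|_\infty+\operatorname{Lip}_y(w)\le C(1+|M|).\tag{4.1}$$
We also use the classical theorem on sums [CIL]. At an interior maximum of $u(x)-v(y)-\frac\alpha2|x-y|^2$, it gives matrices $X,Y$ in the closed semijets with $|X|,|Y|\le3\alpha$ and
$$X[a]-Y[b]\le3\alpha|a-b|^2\qquad\text{for all }a,b.\tag{4.2}$$

The first lemma is a device of Ishii and Lions [IL].

**Lemma 6.** *Let $F$ satisfy (F1) and (F2). Suppose that (4.2) holds and $|X|\le C\alpha$. Then, with $\zeta=|x-x'|+|y-y'|$,*
$$F(M+X,x,y)-F(M+Y,x',y')\le K(1+|M|)\zeta+C\alpha\zeta^2 .$$

*Proof.* Since $P:=Y-X\ge0$, the left side is at most $K(1+|M|+|X|)\zeta-\lambda\operatorname{tr}P$. Choose unit vectors $b,e$ with $Xb\cdot e=|X|$, and put $a=b+se$ in (4.2). This gives $2s|X|\le\operatorname{tr}P+C\alpha s^2$. Take $s=K\zeta/(2\lambda)$. ∎

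**Lemma 7.** $|\bar F(M,x)-\bar F(M,x')|\le C(1+|M|)|x-x'|$.

*Proof.* Let $x\ne x'$, $m=1+|M|$ and $\alpha=m/|x-x'|$. At a maximum point of
$$w(y;M,x)-w(y';M,x')-\tfrac\alpha2|y-y'|^2,$$
(4.1) gives $|y-y'|\le C|x-x'|$. The classical theorem on sums and Lemma 6 yield
$$\bar F(M,x)-\bar F(M,x')\le F(M+X,x,y)-F(M+Y,x',y')\le Cm|x-x'|.$$
Now exchange $x$ and $x'$. ∎

The next lemma is a quantitative form of Evans's perturbed test function argument [E1].

**Lemma 8.** *If $B_\rho(x_1)\subset\Omega$ and $(p,M)\in J^+_\rho u^\varepsilon(x_1)$, then*
$$\bar F(M,x_1)\ge-C(1+|M|)(\rho+\varepsilon^2/\rho^2).$$

*Proof.* Let $P$ be the touching polynomial. Put $w=w(\cdot\,;M,x_1)$, $m=1+|M|$, $\alpha=m/\rho$ and $\mu=C_1m\varepsilon^2/\rho^2$. Maximize
$$u^\varepsilon(x)-P(x)-\mu|x-x_1|^2-\varepsilon^2w(x'/\varepsilon)-\tfrac\alpha2|x-x'|^2$$
over $B_\rho(x_1)\times\mathbb R^n$. If $C_1$ is large, (4.1) and comparison with $(x_1,x_1)$ show that $|x-x_1|<\rho$ at the maximum. Comparison with $(x,x)$ gives $|x-x'|/\varepsilon\le C\rho$.

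The classical theorem on sums provides $X,Y$ with
$$F(M+2\mu I+X,x,x/\varepsilon)\ge0,\qquad F(M+Y,x_1,x'/\varepsilon)\le\bar F(M,x_1).$$
Lemma 6, with $\zeta\le C\rho$, gives $-\bar F(M,x_1)\le C(\mu+m\rho+\alpha\rho^2)$, as claimed. ∎

*Proof of Theorem 2.* The usual barriers, which use only (F1), give
$$|u^\varepsilon-g|+|u-g|\le C\operatorname{dist}(\cdot,\partial\Omega).\tag{4.3}$$
By Lemma 7, the interior Lipschitz estimate applies to $u$. With (4.3), it gives $\operatorname{Lip}_{\bar\Omega}(u)\le C$.

Let $d=\varepsilon^{1/(3n+5)}$ and $\gamma=C_*d$, with $C_*$ to be chosen. By (4.3) we may assume that $\varepsilon$ is small, so that $\gamma\le1$. Let $(x_0,y_0)$ maximize
$$\Phi(x,y)=u^\varepsilon(x)+\gamma|x|^2-u(y)-\frac{|x-y|^2}{2d}$$
over $\bar\Omega\times\bar\Omega$. Comparison with $(x_0,x_0)$ gives $|x_0-y_0|\le C_1d$, where $C_1=2\operatorname{Lip}(u)$.

Suppose that $\operatorname{dist}(x_0,\partial\Omega)>(C_1+2)d$. Apply Theorem 1 to $u^\varepsilon+\gamma|x|^2$ and $u$, with
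$$\alpha=1/d,\qquad r=d,\qquad\eta=d^2,\qquad\text{so that}\quad\rho=c_nd^{3n+4}.$$
The resulting points and matrices satisfy $|x-y|\le Cd$ and $|X|\le C/d$. Since $u$ is a viscosity solution, $\bar F(Y,y)\le0$.

By (a), the pair $X-dI$, $Y+dI$ satisfies (4.2). By Lemma 7 we may apply Lemma 6 to $\bar F$, which gives $\bar F(X,x)\le Cd$. On the other hand, $\varepsilon/\rho=d/c_n$, so Lemma 8 gives $\bar F(X-2\gamma I,x)\ge-Cd$. By (F1), $2n\lambda\gamma\le Cd$, with $C$ independent of $C_*$. This is a contradiction if $C_*$ is large.

Fix such a $C_*$. Then $\operatorname{dist}(x_0,\partial\Omega)\le Cd$, and (4.3) gives $\sup(u^\varepsilon-u)\le\Phi(x_0,y_0)\le Cd$. The opposite bound follows by applying this to $-u^\varepsilon$, $-u$ and the operator $-F(-M,x,y)$. ∎

## 5. Proof of Theorem 3

Set
$$\alpha=d^{\beta-2},\qquad\eta=d^2,\qquad r=d^2/c_n .$$
The radius in Theorem 1 is then $\rho=d^{3n+5}\ge h$. Since $d$ is small, we may assume $r\le d\le1$ and $\tau\le c_0/2$. Note that
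$$\alpha d^2+\alpha\eta+\alpha r+\alpha\tau\le Cd^\beta.\tag{5.1}$$

For $\nu>0$, let $(x_0,y_0)$ maximize
$$\Phi(x,y)=u_h(x)-\nu|x|^2-u(y)-\tfrac\alpha2|x-y|^2$$
over $G\times\bar\Omega$. Below, $o(1)$ refers to $\nu\to0$ with everything else fixed. Since $\nu|x_0|^2$ stays bounded, $\nu|x_0|=o(1)$. Comparison with $(x_0,x_0)$ and the Hölder continuity of $u$ give $|x_0-y_0|\le C_1d$.

If $\operatorname{dist}(x_0,\partial\Omega)\le(C_1+2)d$, then $\max\Phi\le(u_h-u)(x_0)+Cd^\beta$. This is bounded by the right side of the claimed estimate.

Otherwise, $B_r(x_0)$ and $B_r(y_0)$ lie in $\Omega$. Apply Theorem 1 to $u_h-\nu|x|^2$, extended by $-\infty$ off $G$, and to $u$. We obtain $x\in G^\circ$ and $y\in\Omega$ with $|x-y|\le Cd$, and a pair $(q,Y)\in J_\rho^-u(y)$. We also obtain a quadratic polynomial $P\ge u_h$ on $G\cap B_h(x)$ with
$$P(x)=u_h(x),\qquad DP(x)=p+o(1),\qquad D^2P=X+o(1).$$

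Let $m=u_h(x)-u(y)$. We claim that $m\le Cd^\beta+o(1)$, and may assume $m>0$. By (S1), $S[P](x)\le0$. Then (S2), (b) and (5.1) give
$$\mathcal I[P](x)\le\tau m+Cd^\beta+o(1).\tag{5.2}$$

Fix $i,j$ and drop them from the notation. Applying (a) to corresponding columns of $\sigma(x)$ and $\sigma(y)$ gives
$$\operatorname{tr}\big(\sigma\sigma^T(x)X\big)-\operatorname{tr}\big(\sigma\sigma^T(y)Y\big)\le C\alpha|x-y|^2+C\alpha\eta\le Cd^\beta .$$
The lower-order terms satisfy
$$|b(x)\cdot p-b(y)\cdot q|\le K|x-y||p_0|+C\alpha r\le Cd^\beta,$$
$$c(x)u_h(x)-c(y)u(y)-f(x)+f(y)\ge c_0m-Cd .$$
These bounds are uniform in $i,j$. Since $u$ is a supersolution at $y$, they imply
$$\mathcal I[P](x)\ge c_0m-Cd^\beta-o(1).$$
Together with (5.2) and $\tau\le c_0/2$, this proves the claim. By (c),
$$\max\Phi\le m+C\alpha r^2\le Cd^\beta+o(1).$$

In both cases, $u_h(z)-u(z)-\nu|z|^2\le\max\Phi$ for every $z\in G$. Letting $\nu\to0$ bounds $\sup_G(u_h-u)$. The same argument applies to $-u_h$ and $-u$, since the order of the infimum and supremum in (1.2) played no role. ∎

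## 6. Proof of Theorem 4

By changing signs we may assume that $F$ is convex. By the Evans–Krylov and Caffarelli estimates [CC, Chapters 6 and 8], the solutions below are classical, and $|D^2u|\le C$.

The difference $w(\cdot\,;M)-w(\cdot\,;M')$ is periodic and vanishes at $0$. It solves a linear uniformly elliptic equation with right side $O(|M-M'|)$. The Harnack inequality gives
$$\|w(\cdot\,;M)-w(\cdot\,;M')\|_\infty\le C|M-M'|.\tag{6.1}$$

As in [K1], convexity lets us average solutions. As in [CI], we treat the parameter of the corrector as an extra variable. The new point is to let the covariance of the averaging kernel depend on this parameter.

### 6.1. The two-scale solution

For $a\in\mathbb R^n$, let $V_a$ be the bounded solution of
$$V-F(\varepsilon^{-2}D^2V,y)=f(a+\varepsilon y).$$
Put $U(x,y)=V_{x-\varepsilon y}(y)$. Then $u^\varepsilon(x)=U(x,x/\varepsilon)$, and $U$ is periodic in $y$ by uniqueness. Comparison and convexity give
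$$|V_a|\le C,\qquad|V_a-V_{a'}|\le K|a-a'|,\qquad V_a\le\tfrac12(V_{a+z}+V_{a-z})+\tfrac K2|z|^2 .$$
Thus $U$ is continuous and $U(\cdot,y)+\frac K2|x|^2$ is convex. For fixed $\varepsilon$, the Hessians $D^2V_a$ are bounded and Hölder continuous uniformly in $a$. This justifies differentiating under the integrals below.

**Lemma 9.** *We have $|U(x,y)-U(x,y')|\le C\varepsilon^2$. For each $(x,y)$ there is $p$ such that*
$$|U(x+z,y)-U(x,y)-p\cdot z|\le C(\varepsilon^2+|z|^2)\qquad\text{for all }z .$$

*Proof.* Let $m=\varepsilon^{-2}\sup_x\operatorname{osc}U(x,\cdot)<\infty$. Fix $(x,y)$ and a subgradient $p$ of the semiconvex function $U(\cdot,y)$ at $x$. Put
$$e(\zeta,z)=\varepsilon^{-2}\big(U(x+\varepsilon\zeta,y+z)-U(x,y)-\varepsilon p\cdot\zeta\big),\qquad\varphi(z)=e(z,z).$$
The function $\varphi$ solves a linear uniformly elliptic equation with bounded right side. Also $\varphi(0)=0$ and $\varphi\ge-m-\frac K2|z|^2$.

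Let $\ell\ge2\sqrt n$. The Harnack inequality and the Krylov–Safonov estimate give, for some $\gamma=\gamma(n,\lambda,\Lambda)\in(0,1)$,
$$|\varphi|\le C(m+\ell^2)\ \text{ on }B_\ell,\qquad|\varphi|\le C\ell^{-\gamma}(m+\ell^2)\ \text{ on }B_{\sqrt n}.$$
Since $|e(\zeta,z)-\varphi(\zeta)|\le m$, it follows that
$$|e(\cdot,z)|\le C(m+\ell^2)\quad\text{on }B_\ell.\tag{6.2}$$
By semiconvexity, $e(\cdot,z)$ has Lipschitz constant at most $C(m+\ell^2)/\ell$ on $B_{\ell/2}$. Hence, for $z\in[0,1]^n$,
$$|e(0,z)|\le|\varphi(z)|+C(m+\ell^2)/\ell\le C\ell^{-\gamma}(m+\ell^2).$$
Taking the supremum over $x,y,z$ gives $m\le C\ell^{-\gamma}(m+\ell^2)$. A large fixed $\ell$ gives $m\le C$. The second assertion follows from (6.2) with $z=0$ and $\ell$ arbitrary. ∎

### 6.2. Averaging with variable covariance

Let $\|\cdot\|$ be the Frobenius norm and $\mathcal B=\{M\in\mathcal S^n:\|M\|\le R\}$. For $M\in\mathcal B$, let $T_M$ be convolution in $x$ with the centered Gaussian of covariance $2\varepsilon(I-M/(2R))$. This covariance lies between $\varepsilon I$ and $3\varepsilon I$.

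Let $\varphi$ be any of $u$, $f$ and $U(\cdot,y)$. Lemma 9 and the bounds on $D^2u$ and $D^2f$ give
$$|T_M\varphi-\varphi|\le C\varepsilon,\qquad\|D^2T_M\varphi\|\le C,\tag{6.3}$$
with $C$ independent of $R$. Fix $R$ equal to this constant and put $k=\varepsilon/(2R)$. The heat equation reads $\partial_MT_M\varphi=-kD^2T_M\varphi$.

**Lemma 10.** *Let $\varphi$ be as above, and let $\omega:\mathcal B\to\mathbb R$ be $C\varepsilon^2$-Lipschitz. If $M$ minimizes $T_M\varphi(x)+\frac k2\|M\|^2+\omega(M)$ over $\mathcal B$, then $N=D^2T_M\varphi(x)$ satisfies $\|N-M\|\le C\varepsilon$.*

*Proof.* By (6.3), $N\in\mathcal B$. Compare $M$ with $M+t(N-M)$ and let $t\downarrow0$. This gives $k\|N-M\|^2\le C\varepsilon^2\|N-M\|$. ∎

In the rest of the proof, $0<\nu\le\varepsilon$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.

### 6.3. The upper bound

Let $(x,M)\in\mathbb R^n\times\mathcal B$ maximize
$$u^\varepsilon(x)-T_Mu(x)-\varepsilon^2w(x/\varepsilon;M)-\tfrac k2\|M\|^2-\nu\langle x\rangle .$$
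By (6.1) and Lemma 10, $N=D^2T_Mu(x)$ is within $C\varepsilon$ of $M$. Maximality in $x$ then gives $D^2u^\varepsilon(x)\le M+D^2w+C\varepsilon I$. By (1.1), Jensen's inequality and (6.3), at the point $x$ we have
$$u^\varepsilon-f\le\bar F(M)+C\varepsilon\le\bar F(N)+C\varepsilon\le T_M(u-f)+C\varepsilon\le u-f+C\varepsilon .$$
The maximum is therefore at most $C\varepsilon$. Letting $\nu\to0$ gives $u^\varepsilon\le u+C\varepsilon$ everywhere.

### 6.4. The lower bound

Put $\bar U=U(\cdot,0)$ and
$$\Theta(x,y,M)=T_MU(x,y)-T_M\bar U(x)-\varepsilon^2w(y;M).$$
The second derivatives of the Gaussian kernel have $L^1$ norm at most $C/\varepsilon$. So Lemma 9 and (6.1) show that $|\Theta|\le C\varepsilon^2$, that $|D_x^2\Theta|\le C\varepsilon$, and that $\Theta$ is $C\varepsilon^2$-Lipschitz in $M$.

Let $(x,y,M)$ maximize
$$u(x)-T_M\bar U(x)-\tfrac\Lambda\lambda\Theta(x,y,M)-\tfrac k2\|M\|^2-\nu\langle x\rangle .$$
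By Lemma 10, $N=D^2T_M\bar U(x)$ is within $C\varepsilon$ of $M$. Maximality in $x$ gives
$$P:=N-D^2u(x)+C_1\varepsilon I\ge0$$
for some constant $C_1\ge1$.

For a function $\Psi(x,y)$, write $\nabla^2\Psi=\varepsilon^{-2}D_z^2\Psi(x+\varepsilon z,y+z)|_{z=0}$. Maximality along $z\mapsto(x+\varepsilon z,y+z)$ gives $\nabla^2\Theta\ge-\frac\lambda\Lambda P$. Hence
$$\nabla^2T_MU=N+D^2w+\nabla^2\Theta\ge M+D^2w-\tfrac\lambda\Lambda P-C\varepsilon I .$$
By construction, $F(\nabla^2U,y)=U-f$. Jensen's inequality, (1.1), and (F1) for both $F$ and $\bar F$ now give
$$\begin{aligned}T_M(U-f)&\ge F(\nabla^2T_MU,y)\ge\bar F(M)-\lambda\operatorname{tr}P-C\varepsilon\\&\ge\bar F(M-P)-C\varepsilon\ge\bar F(D^2u(x))-C\varepsilon=u(x)-f(x)-C\varepsilon .\end{aligned}$$
By (6.3) and Lemma 9, the maximum is at most $C\varepsilon$. Letting $\nu\to0$ gives $u\le\bar U+C\varepsilon\le u^\varepsilon+C\varepsilon$ everywhere. This proves Theorem 4. ∎
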